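\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\No}{\mathcal{N}}

\begin{document}

\title{An isomorphism theorem for nonsingular Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stationary Bernoulli shifts are classified by their entropy. We take up the isomorphism problem for nonsingular Bernoulli shifts on finite alphabets, with marginals bounded away from zero, which are not equivalent to stationary ones. First, entropy disappears: every such shift absorbs the Bernoulli shift of infinite entropy as a direct factor. Second, under a growth condition, the Hellinger distances between the marginals and their translates determine the shift up to isomorphism, whatever its alphabet, and the shift is isomorphic to a Gaussian system and to a Poisson suspension. Third, for regularly decaying marginals we prove the converse and obtain a complete classification away from one critical value. For example, let the marginals be constant for $n\leq0$ and approach that constant along a ray, at Fisher distance $a_n/\sqrt n$, with $a_n$ monotone. The shift is dissipative if $\lim a_n>\sqrt2$. If $\lim a_n<\sqrt2$ it is ergodic, and two such shifts are isomorphic if and only if $\sum(a_n-a_n')^2/n<\infty$. It follows that ergodic nonsingular Bernoulli shifts cannot be classified by countable structures.
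\end{abstract}

\maketitle

\section{Introduction}

Once a family of nonsingular systems is known to be ergodic, the basic problem is to decide which of its members are isomorphic. Here an isomorphism is a bimeasurable bijection between invariant conull sets which intertwines the transformations and preserves the class of null sets. For stationary Bernoulli shifts the problem was solved by Ornstein \cite{Orn}: entropy is a complete invariant. This paper is about the nonstationary case.

Let $S$ be a finite set with at least two elements, let $\mu=\prod_{n\in\Z}\mu_n$ be a product measure on $S^{\Z}$ and let $(Tx)_n=x_{n+1}$. We always assume the Doeblin condition
\begin{equation}\label{eq:doeblin}
\inf_{n\in\Z,\ a\in S}\mu_n(a)>0.
\end{equation}
Put $\theta_n=(2\sqrt{\mu_n(a)})_{a\in S}\in\R^S$ and
\[
D(r)=\sum_{n\in\Z}\|\theta_{n+r}-\theta_n\|^2 .
\]
By Kakutani's theorem \cite{Kak}, $T$ is nonsingular exactly when $D(1)<\infty$. We then call $(S^{\Z},\mu,T)$ a \emph{nonsingular Bernoulli shift}. We call it \emph{proper} if $\mu$ is not equivalent to a stationary product measure. Shifts which are not proper are covered by Ornstein's theorem.

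The study of these systems goes back to Krengel \cite{Kre} and Hamachi \cite{Ham}. Kosloff \cite{Kos} proved that they are ergodic whenever they are conservative, and Danilenko \cite{Dan} extended this to amenable groups. By the work of Bj\"orklund, Kosloff and Vaes \cite{BKV}, the proper conservative shifts on two symbols are all of type $\mathrm{III}_1$, so orbit equivalence does not distinguish between them. The results closest to the isomorphism problem that we know of are those of Kosloff and Soo \cite{KS1,KS2}, which concern factors. They show that a nonsingular Bernoulli shift has an i.i.d.\ factor, and that if the marginals converge to $p$, then $H(p)$ is the supremum of the entropies of its finitary i.i.d.\ factors. We are not aware of an earlier isomorphism theorem for proper conservative shifts. For random walks, which preserve an infinite measure, there is one due to Aaronson and Keane \cite{AK}.

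Our first result says that entropy plays no role once the maps are only required to be measurable. Let $B$ be the shift on $[0,1]^{\Z}$ with the product of Lebesgue measures.

\begin{thm}\label{thm:absorb}
Every proper nonsingular Bernoulli shift $T$ is isomorphic to $T\times B$. In particular, every stationary Bernoulli shift is a factor of $T$.
\end{thm}

We now describe what replaces entropy. The sequence $b_n=\theta_{n+1}-\theta_n$ is square summable. Let $\hat b(t)=\sum_n b_ne^{int}$ and define the \emph{amplitude} of $T$ to be the even function
\begin{equation}\label{eq:amp}
\rho(t)=\frac{\|\hat b(t)\|}{|e^{it}-1|},\qquad 0<|t|\leq\pi.
\end{equation}
The functions $\rho$ and $D$ determine each other through
\begin{equation}\label{eq:Drho}
D(r)=\frac1{2\pi}\int_{-\pi}^{\pi}|e^{irt}-1|^2\rho(t)^2\,dt .
\end{equation}
Changing $\theta$ by a square summable sequence changes $\rho$ by a function in $L^2$, and $T$ is proper if and only if $\rho\notin L^2$. We say that $T$ is \emph{tame} if
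\[
D(r)=O(r^{1/5}),\qquad r\to\infty.
\]
The exponent has not been optimized. For comparison, conservativity forces $D(r)=O(\log r)$ along a subsequence, since $\int\sqrt{d\mu\circ T^r/d\mu}\,d\mu\leq e^{-D(r)/8}$.

\begin{thm}\label{thm:iso}
Let $T,T'$ be proper tame nonsingular Bernoulli shifts, on possibly different alphabets, with amplitudes $\rho,\rho'$. If $\rho-\rho'\in L^2$, then $T$ and $T'$ are isomorphic.
\end{thm}

The proof shows that such a shift is isomorphic to a nonsingular Poisson suspension in the sense of \cite{DKR} and to a nonsingular Gaussian system in the sense of \cite{AIM}. It also yields analogues of familiar consequences of Ornstein's theory: the shift is isomorphic to its inverse and embeds in a flow. See Section \ref{sec:examples}.

Our third result is a converse. Given a sequence $(\alpha_k)_{k\geq0}$, write $\alpha(s)=\alpha_k$ for $2^k\leq s<2^{k+1}$. We say that $T$ is \emph{regular}, with \emph{profile} $\alpha$, if $\alpha$ is bounded and nonnegative, $\sum_k(\alpha_{k+1}-\alpha_k)^2<\infty$, and
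\[
\int_0^1\left(\rho(t)-\alpha(1/t)\sqrt{\pi/t}\right)^2dt<\infty .
\]
The profile is unique up to a square summable sequence. A regular shift has $D(r)=O(\log r)$ by \eqref{eq:Drho}, so it is tame.

\begin{thm}\label{thm:class}
Let $T,T'$ be proper regular nonsingular Bernoulli shifts with profiles $\alpha,\alpha'$.
\begin{enumerate}
\item[(i)] If $\liminf\alpha_k>\sqrt2$, then $T$ is dissipative. If $\limsup\alpha_k<\sqrt2$, then $T$ is conservative, hence ergodic.
\item[(ii)] Suppose that $\limsup\alpha_k$ and $\limsup\alpha'_k$ are smaller than $\sqrt2$. Then $T$ and $T'$ are isomorphic if and only if $\sum_k(\alpha_k-\alpha'_k)^2<\infty$, that is, if and only if $\rho-\rho'\in L^2$.
\end{enumerate}
\end{thm}

Every dissipative shift is isomorphic to the translation of $\Z\times[0,1]$, so nothing needs to be classified in the first case of (i).

Here is the form which Theorem \ref{thm:class} takes for half sta\-tion\-ary shifts. Let $p$ be a strictly positive probability vector on $S$, and let $v\in\R^S$ satisfy $\sum_a v(a)=0$ and $\sum_a v(a)^2/p(a)=1$. Let $a_n\geq0$ be a sequence of bounded variation, for instance a bounded monotone one. Consider the shifts with
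\begin{equation}\label{eq:family}
\mu_n=p\quad\text{for }n\leq0,\qquad \mu_n=p+\frac{a_n}{\sqrt n}\,v\quad\text{for all large }n .
\end{equation}

\begin{cor}\label{cor:family}
The shift \eqref{eq:family} is proper if and only if $\sum a_n^2/n=\infty$. It is dissipative if $\lim a_n>\sqrt2$ and ergodic if $\lim a_n<\sqrt2$. Two proper shifts of this form, with data $(S,p,v,a)$ and $(S',p',v',a')$ and with both limits smaller than $\sqrt2$, are isomorphic if and only if
\[
\sum_{n\geq1}\frac{(a_n-a'_n)^2}{n}<\infty .
\]
\end{cor}

Thus $S$, $p$ and $v$ are irrelevant. The family $\mu_n(1)=\frac12+c/\sqrt n$ was studied in \cite{VW,KS1}. We find that its critical value is $c=1/\sqrt2$ and that its members with $0<c<1/\sqrt2$ are pairwise nonisomorphic. Each of them is isomorphic to shifts whose limiting marginal has any prescribed positive entropy. We also deduce that, in contrast with Ornstein's theorem, no complete numerical invariant can exist (Corollary \ref{cor:turb}).

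The proof of Theorem \ref{thm:absorb} starts from von Neumann's device for extracting fair bits, which was brought to this setting in \cite{KS1}. We add the observation that, in the absence of an invariant probability, a positive density of fair bits can be redistributed along the orbit so that every site gets infinitely many.

Theorem \ref{thm:iso} is a dynamical counterpart of the asymptotic equivalence of density estimation and Gaussian white noise in statistics \cite{Nus}. In particular we borrow from Brown, Carter, Low and Zhang \cite{BCLZ} the idea of applying quantile transforms to Poisson counts along a binary tree. Here the tree has to be chosen equivariantly and has no root, and the resulting map has to be inverted exactly.

For Theorem \ref{thm:class} we attach to any nonsingular transformation a random sequence whose class modulo $\ell^2$ is an isomorphism invariant. We compute this class in a Gaussian model built from cones, as in the theory of multiplicative chaos \cite{Kah,BM}. The number $\sqrt2$ is the critical parameter of that theory.

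Notation:
\begin{itemize}
\item $C,c$ denote positive constants which may depend on the systems under discussion and may change from line to line.
\item $T\cong T'$ means that $T$ and $T'$ are isomorphic. We use freely that $B\cong B\times B$ and, more generally, that $B$ absorbs any i.i.d.\ process.
\item $\No(w)$ is the normal law with mean $w$ and variance $1$, and $\KL(P|Q)$ is the relative entropy.
\end{itemize}

\section{Proof of Theorem \ref{thm:absorb}}

Let $0,1$ be two letters of $S$ and consider the words $u=001011$ and $u'=001101$. Both end with $1$ and contain $00$ only at the start, so two occurrences of these words never overlap. Call $n$ a \emph{slot} of $x$ if one of them starts at $n$. Let $y$ be obtained from $x$ by turning every occurrence of $u'$ into $u$. Then $x$ and $y$ have the same slots, and $x$ is encoded by $y$ together with one bit at each slot. Let $(Y,\nu,T)$ be the factor defined by $y$.

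Given $y$, the bits are independent, and the odds of $u$ against $u'$ at the slot $n$ are
\[
\frac{\mu_{n+3}(0)\mu_{n+4}(1)}{\mu_{n+3}(1)\mu_{n+4}(0)}=1+O(\|b_{n+3}\|).
\]
By Kakutani's theorem, $\mu$ is equivalent to the measure under which $y$ has law $\nu$ and the bits are independent and fair. Let $E\subset Y$ be the event that $0$ is a slot. By \eqref{eq:doeblin} and the law of large numbers, almost surely the slots have lower density at least $c$ in both directions. In particular the induced map $T_E$ is an invertible nonsingular transformation of $E$.

\begin{lem}\label{lem:noacip}
$T_E$ has no invariant probability which is absolutely continuous with respect to $\nu$.
\end{lem}

\begin{proof}
Otherwise the tower over such a probability is a $T$ invariant measure $m\ll\nu$ with $m(E)=1$. By Fatou's lemma,
\[
c\,m(Y)\leq\liminf_{N\to\infty}\int\frac1N\sum_{n=0}^{N-1}1_E\circ T^n\,dm=1 .
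\]
Normalizing $m$ and adding fair bits, we get a $T$ invariant probability $\tilde m\ll\mu$ on $S^{\Z}$. By the zero-one law, the restrictions of $\tilde m$ and $\mu$ to the coordinates in $[n,\infty)$ are at a distance in total variation which tends to $0$. Hence $\tilde m$ is the weak limit of the translates of $\mu$, and so it is a stationary product measure. Kakutani's dichotomy gives $\tilde m\sim\mu$, which is impossible as $T$ is proper.
\end{proof}

\begin{lem}\label{lem:hotel}
For almost every $y$ there is a bijection between $\Z\times\N$ and the set of slots of $y$ which depends measurably and equivariantly on $y$.
\end{lem}

\begin{proof}
Hajian and Kakutani \cite{HK} proved that an invertible nonsingular transformation without an equivalent invariant probability has a weakly wandering set of positive measure. By Lemma \ref{lem:noacip}, every $T_E$ invariant set of positive measure therefore contains a set $W$ of positive measure for which the sets $T_E^{n_i}W$, $i\in\N$, are pairwise disjoint for some integers $n_i$.

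Fix an injection $i:\Z\times\N\to\N$ and suppose that the orbit of $y$ meets $W$. Given $(n,k)\in\Z\times\N$, let $d$ be the first integer, in a fixed enumeration of $\Z$, with $T^{n+d}y\in W$. Send $(n,k)$ to the slot reached from the slot $n+d$ by moving $n_{i(d,k)}$ slots forward. By disjointness, the image determines $i(d,k)$. It therefore determines $d$, $k$ and the slot $n+d$. So we have an equivariant injection of $\Z\times\N$ into the slots, defined on the saturation of $W$. Countably many such saturations exhaust $Y$.

The map $n\mapsto(n,1)$ is an injection in the other direction. The Schr\"oder--Bernstein bijection built from the two is measurable and equivariant.
\end{proof}

Reading the bits through this bijection gives an array of fair bits indexed by $\Z\times\N$, which is independent of $y$. Thus $T\cong Y\times B\cong Y\times B\times B\cong T\times B$. \qed

\section{Proof of Theorem \ref{thm:iso}}

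\subsection{Some facts about nonsingular Gaussian systems}\label{sec:gauss}

We refer to \cite{AIM} for this material. Let $H$ be a separable real Hilbert space and let $W=(W(h))_{h\in H}$ be its isonormal Gaussian process. By the Cameron--Martin theorem, each affine isometry $h\mapsto Oh+b$ of $H$ induces a nonsingular transformation $W\mapsto OW+b$ of the underlying probability space. Conjugate affine isometries induce isomorphic transformations.

We only need the case in which $O$ is isomorphic to the shift of $\ell^2(\Z;\ell^2)$. Then $b$ has a vector valued Fourier transform and \eqref{eq:amp} defines an amplitude $\rho$. Formula \eqref{eq:Drho} holds with $D(r)=\|b+Ob+\dots+O^{r-1}b\|^2$. We denote the resulting system by $G_\rho$. The following standard observation justifies the notation.

\begin{lem}\label{lem:gauss}
If $\rho-\rho'\in L^2$, then $G_\rho\cong G_{\rho'}$.
\end{lem}

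\begin{proof}
For $0<t<\pi$ choose measurably a unitary operator $V(t)$ with
\[
\|V(t)\hat b(t)-\hat b'(t)\|=\big|\,\|\hat b(t)\|-\|\hat b'(t)\|\,\big|=|e^{it}-1|\,|\rho(t)-\rho'(t)|,
\]
and let $V(-t)$ be its complex conjugate. Multiplication by $V(\cdot)$ is an orthogonal operator $V$ which commutes with $O$, and $Vb-b'=Oh_0-h_0$ for some $h_0\in H$. The map $h\mapsto Vh+h_0$ is the required conjugacy.
\end{proof}

By Theorem \ref{thm:absorb} and Lemma \ref{lem:gauss}, Theorem \ref{thm:iso} follows from the next statement, which occupies the rest of this section.

\begin{prop}\label{prop:main}
If $T$ is a tame nonsingular Bernoulli shift with amplitude $\rho$, then $T\times B\cong G_\rho$.
\end{prop}

\subsection{From Bernoulli shifts to Poisson suspensions}

Call a real sequence $(\lambda_n)_{n\in\Z}$ \emph{tame} if $\sum_n(\lambda_{n+r}-\lambda_n)^2\leq Cr^{1/5}$ for all $r\geq1$. If $T$ is tame, so is each sequence $(\mu_n(a))_n$.

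\begin{lem}\label{lem:l4}
For every tame sequence there is $\lambda\in\R$ with $\sum_n(\lambda_n-\lambda)^4<\infty$.
\end{lem}

\begin{proof}
Let $A_j(n)$ be the average of the sequence over $[n,n+2^j)$. The sequence $A_{j+1}-A_j$ has $\ell^2$ norm at most $C2^{j/10}$ and, by Cauchy--Schwarz, $\ell^\infty$ norm at most $C2^{j/10-j/2}$. Its $\ell^4$ norm is therefore at most $C2^{j/10-j/4}$, which is summable. So $A_j-A_0$ converges in $\ell^4$. The increments of $A_j$ tend to zero, so $\lim A_j$ is constant.
\end{proof}

For a tame sequence which is bounded below by a positive constant, let $P_{(\lambda_n)}$ be the shift on a sequence of independent Poisson variables with means $\lambda_n$. It is nonsingular by Kakutani's theorem.

\begin{lem}\label{lem:poisson}
If $T$ is tame, then $T\times B\cong\prod_{a\in S}P_{(\mu_n(a))}\times B$.
\end{lem}

\begin{proof}
Split off from $B$ an i.i.d.\ sequence $(K_n)$ of Poisson variables with mean $1$. We use Meshalkin's matching \cite{Mes}. At each site $n$ write one opening bracket followed by $K_n$ closing brackets, and pair the brackets in the usual way. The random walk with steps $1-K_n$ is centered, so almost surely every bracket is paired. The opening bracket at $n$ is paired with a closing bracket at $n+R_n$, where $R_n$ is a first passage time of this walk. The $R_n$ are identically distributed, and $\PP(R_0>r)=O(r^{-1/2})$ because the steps have finite variance \cite[XII.7]{Fel}.

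Move the letter $x_n$ to the closing bracket paired with the opening bracket at $n$. This is an equivariant bijection, and it leaves a word of length $K_n$ at each site $n$. We have
\[
\E\sum_n\|\theta_{n+R_n}-\theta_n\|^2=\sum_r\PP(R_0=r)D(r)<\infty .
\]
Apply Kakutani's theorem conditionally on $(K_n)$. It shows that we may replace the law of the letters by the one in which they are independent and those lying at the site $n$ have law $\mu_n$.

Under the new law, the numbers of letters $a$ at sites $n$ are independent Poisson variables with means $\mu_n(a)$. Given these numbers, the word at each site is uniformly distributed among the possible arrangements. The arrangement and one coordinate of the remaining copy of $B$ can be encoded bijectively by a single uniform variable, which is then independent of the numbers.
\end{proof}

\subsection{The quantile transform}

Let $m\geq0$ be an integer, let $q\in[\frac1{12},\frac{11}{12}]$ and put $s=\sqrt{mq(1-q)}$. Let $k_m(z)$ be the nondecreasing function which maps $\No(0)$ to the binomial law $\mathrm{Bin}(m,q)$. Call its level sets \emph{cells}. The quantile inequality of Koml\'os, Major and Tusn\'ady gives
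\begin{equation}\label{eq:kmt}
|k_m(z)-mq-sz|\leq C(1+z^2),
\end{equation}
uniformly in $m$ and $q$. For $|z|\leq c\sqrt m$ see \cite{KMT,MZ}. For larger $|z|$ the inequality is trivial, since its left side is at most $m+|z|\sqrt m$.

For $\beta\in\R$ let $P_{m,\beta}$ be the probability on $\R$ whose density with respect to $\No(0)$ is proportional to $e^{\beta k_m(z)}$. It can be sampled in two steps. First draw $k$ from the binomial law whose log-odds exceed those of $q$ by $\beta$. Then draw $z$ from $\No(0)$ conditioned on the cell of $k$.

\begin{lem}\label{lem:quantile}
Let $\beta,w\in\R$ and $M=1+w^2+\beta^2m$.
\begin{enumerate}
\item[(i)] $\KL(P_{m,\beta}|\No(w))\leq C\big((\beta s-w)^2M+\beta^2M^2\big)$.
\item[(ii)] The difference $k_{m+1}-k_m$ takes only the values $0$ and $1$. Under $P_{m,\beta}$ it equals $1$ with probability $q$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $P=P_{m,\beta}$ and $Q=\No(w)$, with densities $f$ and $g$. Up to an additive constant, $\log(f/g)$ equals
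\[
\Lambda(z)=(\beta s-w)z+\beta\,(k_m(z)-mq-sz).
\]
Let $J=\KL(P|Q)+\KL(Q|P)=\int\Lambda\,(f-g)$. Since $\int(\sqrt f-\sqrt g)^2\leq J$, the Cauchy--Schwarz inequality gives
\[
J\leq\big(\|\Lambda\|_{L^2(P)}+\|\Lambda\|_{L^2(Q)}\big)^2 .
\]
By \eqref{eq:kmt} it remains to check that $z$ has fourth moment at most $CM^2$ under both measures. This is clear for $Q$. The density of $P$ with respect to $\No(0)$ is a binomial likelihood ratio, whose second moment is at most $e^{C\beta^2m}$. Hence $P(|z|>t)\leq2e^{C\beta^2m-t^2/4}$, which suffices.

(ii) Let $F_m$ and $f_m$ be the distribution function and the weights of $\mathrm{Bin}(m,q)$. Then $F_{m+1}(k)=F_m(k)-qf_m(k)$. So on the cell of $k$, the function $k_{m+1}$ equals $k+1$ on an upper part of relative $\No(0)$ measure $q$, and equals $k$ on the rest. The density of $P_{m,\beta}$ with respect to $\No(0)$ is constant on cells.
\end{proof}

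\subsection{From Poisson suspensions to Gaussian systems}

Fix a tame sequence $(\lambda_n)$ which is bounded below by a positive constant. Let $\lambda$ be its limit and put $\eta_n=(\lambda_n-\lambda)/\sqrt\lambda$. Let $G_{(\eta_n)}$ be the shift on a sequence of independent variables with laws $\No(\eta_n)$.

\begin{prop}\label{prop:kmt}
$P_{(\lambda_n)}\times B\cong G_{(\eta_n)}\times B$.
\end{prop}

This implies Proposition \ref{prop:main}. Indeed, let $p=\lim\mu_n$. Together with Lemma \ref{lem:poisson}, it shows that $T\times B$ is isomorphic to the product of $B$ and the shift on independent standard Gaussian vectors translated by $((\mu_n(a)-p(a))/\sqrt{p(a)})_{a\in S}$. By Lemma \ref{lem:l4}, this sequence of means differs from $\theta_n-2\sqrt p$ by a square summable sequence. Viewing $B$ as the shift on countably many further centered Gaussian coordinates, we obtain $G_\rho$.

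\begin{proof}[Proof of Proposition \ref{prop:kmt}]
\textbf{The tree.} We use one copy of $B$ to choose a binary tree of intervals. Let $\mathcal M_0=\Z$ and let $\mathcal M_j$ be a maximal subset of $\mathcal M_{j-1}$ whose points are at mutual distances at least $4^j$. Such sets can be chosen as measurable equivariant functions of $B$ \cite[Section 4]{KST}. By induction, the gaps of $\mathcal M_j$ lie between $4^j$ and $3\cdot4^j$. So each half open interval between consecutive points of $\mathcal M_j$ is a union of at least $2$ and at most $12$ such intervals for $\mathcal M_{j-1}$. Split these off one at a time, starting from the left. The intervals which get split in this process are the \emph{nodes of level $j$}.

Each node $I$ has a left child $I_0$ and a right child $I_1$, which are nodes or single sites, and $q_I=|I_0|/|I|\in[\frac1{12},\frac{11}{12}]$. A node of level $j$ has length between $4^{j-1}$ and $3\cdot4^j$, and a site lies in at most $11$ nodes of level $j$. Since $\PP(n\in\mathcal M_j)\leq4^{-j}$, almost surely every finite set is contained in a node. The map $I\mapsto\min I_1$ is then an equivariant bijection between the nodes and $\Z$. From now on we condition on the tree.

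Define the Haar functions and the coefficients
\[
\psi_I=\sqrt{|I|q_I(1-q_I)}\left(\frac{1_{I_0}}{|I_0|}-\frac{1_{I_1}}{|I_1|}\right),\qquad w_I=\sum_n\eta_n\psi_I(n).
\]
The $\psi_I$ are orthonormal and have mean zero. So $w_I^2\leq|I|^{-1}\sum_{n<n'}(\eta_n-\eta_{n'})^2$, where $n,n'$ range over $I$, and tameness gives
\begin{equation}\label{eq:haar}
\sum_{I\text{ of level }j}w_I^2\leq C\,4^{j/5}.
\end{equation}

If the $g_n$ are independent with laws $\No(\eta_n)$, then their Haar coefficients have law $Q=\prod_I\No(w_I)$. These coefficients determine $g$ up to an additive constant. The constant is fixed by the law of large numbers, as the averages of $g$ over $[-N,N]$ tend to $0$. So it suffices to encode the Poisson variables $(N_n)$ and a second copy of $B$, equivariantly and injectively, by a family $(Z_I)$ whose law is equivalent to $Q$.

\textbf{The map.} The second copy of $B$ provides an independent uniform variable for each node. Write $N_I=\sum_{n\in I}N_n$. Take $m=N_I$ and $q=q_I$ in the previous subsection, and use the uniform variable of $I$ to draw $Z_I$, monotonically, from $\No(0)$ conditioned on the cell of $N_{I_0}$. Thus
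\[
N_{I_0}=k_{N_I}(Z_I).
\]
Fix a node $J$, condition on $N_J$, and reveal the variables $Z_I$, $I\subset J$, one at a time, parents before children. When $I$ is reached, $N_I$ is known, and $Z_I$ has conditional law $P_{N_I,\beta_I}$. Here
\[
\beta_I=\log(\bar\lambda_{I_0}/\bar\lambda_{I_1}),
\]
and a bar denotes the average over an interval.

By Lemma \ref{lem:l4} and H\"older's inequality, $|\bar\lambda_I-\lambda|\leq C|I|^{-1/4}$. Let $\bar s=\sqrt{\lambda|I|q_I(1-q_I)}$, so that $w_I=\bar s(\bar\lambda_{I_0}-\bar\lambda_{I_1})/\lambda$. It follows that
\[
\beta_I\bar s=w_I\big(1+O(|I|^{-1/4})\big),\qquad \beta_I^2\leq Cw_I^2/|I| .
\]
Put $x_I=N_I/(\lambda|I|)$. For $m=N_I$ we have $s=\bar s\sqrt{x_I}$. Therefore
\[
|\beta_Is-w_I|\leq C|w_I|\big(|I|^{-1/4}+|x_I-1|\big),\qquad \beta_I^2N_I\leq Cw_I^2x_I .
\]
Since $w_I^2\leq C|I|^{1/5}$ by \eqref{eq:haar}, Lemma \ref{lem:quantile}(i) yields
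\begin{equation}\label{eq:node}
\KL\big(P_{N_I,\beta_I}\,|\,\No(w_I)\big)\leq Cw_I^2(1+x_I)^2\Big(|I|^{-3/10}+|I|^{1/5}(x_I-1)^2\Big).
\end{equation}

\textbf{The law of $Z$ is equivalent to $Q$.} Every fixed $L^r$ norm of $x_I-1$ is $O(|I|^{-1/4})$. So the right side of \eqref{eq:node} has expectation at most $Cw_I^2|I|^{-3/10}$. By \eqref{eq:haar} these bounds have a finite sum over all nodes. By convexity and the chain rule, the relative entropy of $(Z_I)_{I\subset J}$ with respect to the corresponding marginal of $Q$ is bounded uniformly in $J$. Hence the law $P$ of $Z$ satisfies $P\ll Q$.

Given $N_J$ and all $Z_I$ with $I\not\subset J$, the vector $(Z_I)_{I\subset J}$ has a strictly positive density. So the set $\{dP/dQ>0\}$ does not depend on these coordinates, modulo $Q$. As $J$ is arbitrary, the zero-one law gives $P\sim Q$.

\textbf{The map is injective.} The uniform variables can be read off from $N$ and $Z$, so we have to show that $N$ is a measurable function of $Z$. Fix a site, and let $J_1\subset J_2\subset\cdots$ be the nodes containing it. Their lengths grow geometrically. Let $\mathcal G_i$ be the event
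\[
\big|N_{J_i}-\lambda|J_i|\big|\leq C_1|J_i|^{3/4}.
\]
If $C_1$ is large, Chebyshev's inequality gives $\sum_i\PP(\mathcal G_i^c)<\infty$.

For a large integer $K$, assign to $J_K$ the deterministic count $\lceil\lambda|J_K|+C_1|J_K|^{3/4}\rceil$. Pass counts down the tree by the rule that a node $I$ with count $m$ gives $k_m(Z_I)$ to $I_0$ and the rest to $I_1$. The resulting counts are functions of $Z$. Let $\Delta_i$ be the count of $J_i$ minus $N_{J_i}$. On $\mathcal G_K$ we have $0\leq\Delta_K\leq C|J_K|^{3/4}$, and Lemma \ref{lem:quantile}(ii) shows that all $\Delta_i$ are nonnegative. More precisely, $\Delta_{i-1}$ is the number of integers $m\in[N_{J_i},N_{J_i}+\Delta_i)$ for which raising the count of $J_i$ from $m$ to $m+1$ raises the count of $J_{i-1}$.

Condition on $N_{J_K},Z_{J_K},\dots,Z_{J_{i+1}}$, which determine $N_{J_i}$ and $\Delta_i$. Assume that $\mathcal G_i$ and $\mathcal G_K$ hold and that $i$ is large, and write $I=J_i$. By \eqref{eq:node} and Pinsker's inequality, the conditional law of $Z_I$ is within $C|I|^{-1/20}$ of $\No(w_I)$ in total variation. For each $m\geq N_I$, Lemma \ref{lem:quantile}(i) with $\beta=w_I/s$ shows that $P_{m,\beta}$ is also within $C|I|^{-1/20}$ of $\No(w_I)$. By Lemma \ref{lem:quantile}(ii), the conditional expectation of $\Delta_{i-1}$ is therefore at most
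\[
\left(\frac{|J_{i-1}|}{|J_i|}+C|J_i|^{-1/20}\right)\Delta_i .
\]
The error terms are summable in $i$ and the ratios are at least $\frac1{12}$. Hence, for fixed large $i_0$,
\[
\E\big(\Delta_{i_0};\ \mathcal G_{i_0+1}\cap\dots\cap\mathcal G_K\big)\leq C|J_K|^{3/4}\frac{|J_{i_0}|}{|J_K|}\xrightarrow[K\to\infty]{}0 .
\]
When $\Delta_{i_0}=0$, all the counts inside $J_{i_0}$ are the true ones. Letting $K\to\infty$ and then $i_0\to\infty$, we see that the Poisson variable at our site is a limit in probability of functions of $Z$ and the tree. This completes the proof of the proposition, and with it that of Theorem \ref{thm:iso}.
\end{proof}

\section{Proof of Theorem \ref{thm:class}}

\subsection{An invariant of nonsingular transformations}

Let $(X,\mu,T)$ be an invertible nonsingular transformation of a standard probability space and put $\omega_n=d\mu\circ T^n/d\mu$. Let $\zeta=\sum_{j\geq0}\zeta_j2^j$ be an independent $2$-adic integer with the Haar distribution. Write
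\[
U_k=\sum_{j<k}\zeta_j2^j,\qquad \chi_k(\zeta)=\sum_{j<k}2^{j-k}\big(\zeta_j-\tfrac12\big),\qquad I_k=[-U_k,\,2^k-U_k)\cap\Z .
\]
The sets $\{(T^nx,\zeta+n):n\in I_k\}$ partition the product space. The measurable unions of these sets form a $\sigma$-algebra $\mathcal F_k$, which decreases with $k$. Define
\[
M_k^\mu=\E_\mu(\chi_k\,|\,\mathcal F_k)=\frac{\sum_{n\in I_k}\omega_n(x)\chi_k(\zeta+n)}{\sum_{n\in I_k}\omega_n(x)},\qquad
\Phi_k^\mu(x)=\int M_k^\mu(x,\zeta)^2\,d\zeta .
\]
Thus $M_k^\mu$ is the rescaled center of mass of the weights $\omega_n$ in a random interval of length $2^k$ around the origin.

\begin{lem}\label{lem:inv}
If $\mu'$ is a probability equivalent to $\mu$, then almost everywhere
\[
\sum_k\left(\sqrt{\Phi_k^\mu}-\sqrt{\Phi_k^{\mu'}}\right)^2<\infty .
\]
\end{lem}

\begin{proof}
By the triangle inequality it is enough to compare each of the two measures with $\nu=(\mu+\mu')/2$. Let $f=d\mu/d\nu\leq2$, $f_k=\E_\nu(f|\mathcal F_k)$ and $e_k=\E_\mu\log f_k$. The sequence $e_k$ is nonincreasing and lies in $[0,\log2]$.

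Let $j<k$. The digit $\zeta_j$ is $\mathcal F_j$ measurable. Given $\mathcal F_k$, the conditional measures of $\mu$ and $\nu$ on $\mathcal F_j$ have Radon--Nikodym derivative $f_j/f_k$. Pinsker's inequality gives
\[
\E_\mu\big(\E_\mu(\zeta_j|\mathcal F_k)-\E_\nu(\zeta_j|\mathcal F_k)\big)^2\leq e_j-e_k .
\]
By Cauchy--Schwarz,
\[
\sum_k\E_\mu(M_k^\mu-M_k^\nu)^2\leq\sum_k\sum_{j<k}2^{j-k}(e_j-e_k)\leq\log2\sum_{m\geq1}m2^{-m}<\infty .
\]
The claim follows from the triangle inequality in $L^2(d\zeta)$.
\end{proof}

\subsection{The cone model}

Let $H=L^2(\R\times[1,\infty),\,s^{-2}dy\,ds)$ and let $O$ be the translation $Oh(y,s)=h(y+1,s)$, which is isomorphic to the shift of $\ell^2(\Z;\ell^2)$. For $n\in\Z$ let
\[
\Co_n=\{(y,s):|y-n|\leq s/2\}.
\]
Given a bounded nonnegative sequence $\alpha$, put $\varphi_n(y,s)=\alpha(s)1_{\Co_n}(y,s)$. The differences $\varphi_n-\varphi_0$ belong to $H$. The \emph{cone model} of $\alpha$ is the Gaussian system of $h\mapsto Oh+\varphi_{-1}-\varphi_0$. Equivalently, it is the translation acting on the field $\varphi_0+W$. Its cocycle is
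\begin{equation}\label{eq:cocycle}
\omega_n=\exp\Big(W(\varphi_n-\varphi_0)-\tfrac12\|\varphi_n-\varphi_0\|^2\Big).
\end{equation}

\begin{lem}\label{lem:cone}
A proper regular Bernoulli shift with profile $\alpha$ is isomorphic to the cone model of $\alpha$.
\end{lem}

\begin{proof}
By Plancherel's theorem in the variable $y$, we have $\|\varphi_r-\varphi_0\|^2=\frac1{2\pi}\int_\R|e^{irt}-1|^2\sigma(t)\,dt$, where $\sigma$ is even and, for $t>0$,
\[
\sigma(t)=\frac1t\int_t^\infty\alpha(v/t)^2K(v)\,dv,\qquad K(v)=\frac{4\sin^2(v/2)}{v^2}.
\]
The squared amplitude of the model is the $2\pi$-periodization of $\sigma$. Since $\sigma(t)\leq Ct^{-2}$, the amplitude differs from $\sqrt\sigma$ by a bounded function on $[-\pi,\pi]$.

Set $\alpha(s)=0$ for $s<1$ and $\alpha_k=0$ for $k<0$. We have $\int_0^\infty K=\pi$ and $K(v)\leq\min(1,4v^{-2})$. By the triangle inequality in $L^2(K\,dv)$,
\begin{align*}
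\int_0^1\Big(\sqrt{\sigma(t)}-\alpha(1/t)\sqrt{\pi/t}\Big)^2dt
&\leq\int_0^1\int_0^\infty\big(\alpha(v/t)-\alpha(1/t)\big)^2K(v)\,dv\,\frac{dt}t\\
&\leq C\sum_{m\in\Z}2^{-|m|}\sum_{k\in\Z}(\alpha_{k+m}-\alpha_k)^2 .
\end{align*}
This is finite, because the inner sum is at most $m^2\sum_k(\alpha_{k+1}-\alpha_k)^2$. Now apply Theorem \ref{thm:absorb}, Proposition \ref{prop:main} and Lemma \ref{lem:gauss}.
\end{proof}

In the cone model, $M_k=M_k^\mu$ has a statistical meaning which we use from now on. Choose $U=U_k$ uniformly in $\{0,\dots,2^k-1\}$ and observe $\varphi_U+W$. By \eqref{eq:cocycle}, the posterior law of $U$ is given by the normalized weights $\omega_n$, $n\in I_k$. So $M_k$ is the posterior mean of $\chi=2^{-k}(U-\E U)$. Let $U'$ be a sample from the posterior law, conditionally independent of $U$, and let $\chi'=2^{-k}(U'-\E U)$.

Fix $\gamma<\sqrt2$. In the next two lemmas the constants depend only on $\gamma$, and $\alpha$ is any sequence with values in $[0,\gamma]$.

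\begin{lem}\label{lem:collision}
There is $\kappa\in[\frac12,1)$ such that $\PP(|U-U'|\leq2^j)\leq C\kappa^{k-j}$ for all $0\leq j\leq k$.
\end{lem}

\begin{proof}
This is a form of the usual moment estimate for subcritical chaos under the rooted measure. The intersection $\Co_*$ of the cones $\Co_0,\dots,\Co_{2^k-1}$ carries no information about $U$. Put $\tilde\varphi_n=\alpha1_{\Co_n\setminus\Co_*}\in H$ and
\[
L_n=\exp\Big(W(\tilde\varphi_n)+\langle\tilde\varphi_U,\tilde\varphi_n\rangle-\tfrac12\|\tilde\varphi_n\|^2\Big),\qquad 0\leq n<2^k .
\]
Let $L=2^{-k}\sum_nL_n$, and let $L'$ be the same expression with the sum restricted to $|n-U|\leq2^j$. The probability to be estimated is $\E(L'/L)$. Since $L$ is the density of the law of $\tilde\varphi_U+W$ with respect to that of $W$, we have $\E L^{-1}=1$. Choose $0<\epsilon<1$ with $(1+\epsilon)\gamma^2<2$. As $L'\leq L$,
\begin{equation}\label{eq:LL}
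\E(L'/L)\leq\E(L'/L)^{\epsilon/2}\leq\big(\E(L')^\epsilon\big)^{1/2}\big(\E L^{-\epsilon}\big)^{1/2}\leq\big(\E(L')^\epsilon\big)^{1/2}.
\end{equation}

Fix $U=u$ and condition on the restriction of $W$ to $\Co_u$. The conditional expectation of $L_n$ is $\exp(X_n+v_n/2)$, where $X_n=W(\tilde\varphi_n1_{\Co_u})$ and $v_n=\|\tilde\varphi_n1_{\Co_u}\|^2$. On each side of $u$ the sets $\Co_n\cap\Co_u$ are nested, so the $X_n$ are the values of a Brownian motion at the times $v_n$. The section of $(\Co_n\cap\Co_u)\setminus\Co_*$ at height $s$ is negligible if $s\leq|n-u|$, and has length at most $\min(s,2^k)$ otherwise. Hence
\[
v_n\leq\gamma^2\left(\log\frac{2^k}{\max(1,|n-u|)}+1\right).
\]
Divide the range of $n$ into the shells $|n-u|\leq1$, for $i=0$, and $2^{i-1}<|n-u|\leq2^i$, for $1\leq i\leq j$. On the $i$-th shell $v_n\leq\tau_i:=\gamma^2((k-i)\log2+2)$. We use Jensen's inequality, the subadditivity of $t\mapsto t^\epsilon$ and the reflection principle, and get
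\[
\E(L')^\epsilon\leq C\sum_{i\leq j}2^{-\epsilon(k-i)}e^{\epsilon(1+\epsilon)\tau_i/2}\leq C\,2^{-\epsilon(1-(1+\epsilon)\gamma^2/2)(k-j)} .
\]
Together with \eqref{eq:LL} this proves the lemma.
\end{proof}

Write $H=\bigoplus_{j\geq0}H_j$, where $H_j$ corresponds to the layer $2^j\leq s<2^{j+1}$. Let $g_n^j\in H_j$ be the indicator of the part of $\Co_n$ in this layer. Let $\Gamma_{jk}\in H_j$ be the posterior covariance of $\chi$ and $g^j_U$. We need two identities:
\begin{equation}\label{eq:derivs}
\nabla^jM_k=\alpha_j\Gamma_{jk},\qquad \frac{\partial}{\partial(\alpha_j^2)}\,\E M_k^2=\E\|\Gamma_{jk}\|^2 ,
\end{equation}
where $\nabla^j$ is the gradient with respect to $W$ in the directions of $H_j$. The first follows by differentiating the posterior weights. The second is the standard formula for the derivative of a mean square error in Gaussian noise, cf.\ \cite{GWSV}. To see it, note that observing the $j$-th layer with $\alpha_j^2=\tau$ amounts to observing, up to time $\tau$, a Brownian motion with drift $g^j_U$ in the finite dimensional span of the $g^j_n$. By It\^o's formula, the posterior mean of $\chi$ is a martingale in $\tau$ with quadratic variation $\|\Gamma_{jk}\|^2d\tau$.

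\begin{lem}\label{lem:cov}
For all $j,k$ we have $\E\|\Gamma_{jk}\|^2\leq C\kappa^{|k-j|}$. For all large $k$ we have $\E\|\Gamma_{kk}\|^2\geq c$.
\end{lem}

\begin{proof}
Let $j<k$. Then
\[
\E\|\Gamma_{jk}\|^2=\E\big[(\chi-M_k)(\chi'-M_k)\langle g_U^j,g_{U'}^j\rangle\big].
\]
The inner product is at most $1$ and vanishes if $|U-U'|>2^{j+1}$, so Lemma \ref{lem:collision} applies. If $j\geq k$, then $\|\Gamma_{jk}\|^2\leq\max_{0\leq n<2^k}\|g_n^j-g_0^j\|^2\leq2^{k-j}$.

For the lower bound, let $e\in H_k$ be the indicator of $\{s/2\leq y\leq s/2+2^k\}$ in the $k$-th layer. Then $\|e\|\leq1$ and $\langle g_n^k,e\rangle=2^{-k-1}n$ for $0\leq n<2^k$. So $\langle\Gamma_{kk},e\rangle$ is half the posterior variance of $\chi$, and its expectation is $\frac14\E(\chi-\chi')^2$. By Lemma \ref{lem:collision} there is $m$ such that $|\chi-\chi'|>2^{-m}$ with probability at least $\frac12$ for all $k\geq m$.
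\end{proof}

\subsection{Proof of Theorem \ref{thm:class}}

By Lemma \ref{lem:cone} we may work with cone models, and we may change finitely many terms of the profiles.

\textbf{Proof of (i).} Recall that $T$ is conservative if $\sum_{n\in\Z}\omega_n=\infty$ almost everywhere, and dissipative if the sum is finite almost everywhere. If $\sup\alpha_k<\sqrt2$, then by Lemma \ref{lem:collision}
\[
\E\Big(\sum_{n\in I_k}\omega_n\Big)^{-1}=\PP(U'=U)\xrightarrow[k\to\infty]{}0 .
\]
So $T$ is conservative, and it is ergodic by \cite[Theorem 3]{Kos}.

Suppose that $\inf\alpha_k=\gamma>\sqrt2$. By \eqref{eq:cocycle}, the conditional expectation of $\omega_n$ given the restriction of $W$ to $\Co_0$ is $\exp(-X_n-v_n/2)$. Here $X_n=W(\alpha1_{\Co_0\setminus\Co_n})$, and its variance satisfies $v_n\geq\gamma^2\log|n|$. The sets $\Co_0\setminus\Co_n$ increase as $n$ moves away from $0$ in either direction. So $X_n/v_n\to0$ almost surely, by the law of large numbers for Brownian motion. The conditional expectations are thus at most $|n|^{-\gamma^2/2+o(1)}$, and $\sum\omega_n<\infty$ almost surely.

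\textbf{Proof of (ii).} If $\alpha-\alpha'\in\ell^2$, then Theorem \ref{thm:iso} applies. Conversely, suppose that $T\cong T'$ and that both profiles take values in $[0,\gamma]$, $\gamma<\sqrt2$. We may regard the two cone models as one transformation with two equivalent probabilities $\mu,\mu'$. Write $\Phi_k=\Phi_k^\mu$ and $\Phi_k'=\Phi_k^{\mu'}$, and put $m_k=\E_\mu\Phi_k$ and $m_k'=\E_{\mu'}\Phi'_k$. Define $\delta_k>0$ and $h_k$ by
\[
\delta_k^2=2^{-k}+\sum_{j\geq0}\kappa^{|k-j|/2}\big((\alpha_j-\alpha_k)^2+(\alpha'_j-\alpha'_k)^2\big),\qquad h_k=\alpha_k+\alpha'_k+\delta_k .
\]
The increments of the profiles are square summable, so $\delta\in\ell^2$. Note also that
\begin{equation}\label{eq:hk}
\alpha_j,\ \alpha'_j\leq h_k\,\kappa^{-|k-j|/4}.
\end{equation}

We first compare the means. Change $\alpha'$ into $\alpha$ one layer at a time. This is legitimate because $\E M_k^2$ is a continuous function of the Gram matrix of the vectors $\varphi_n-\varphi_0$, $0\leq n<2^k$. By \eqref{eq:derivs} and Lemma \ref{lem:cov},
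\[
m_k-m_k'=\sum_jA_{jk}\big(\alpha_j^2-(\alpha'_j)^2\big),\qquad 0\leq A_{jk}\leq C\kappa^{|k-j|},
\]
and $A_{kk}\geq c$ for large $k$. Replacing $\alpha_j,\alpha_j'$ by $\alpha_k,\alpha_k'$ in this sum changes it by at most $Ch_k\delta_k$. Hence, for large $k$,
\begin{equation}\label{eq:means}
|m_k-m'_k|\geq c\,\big|\alpha_k^2-(\alpha'_k)^2\big|-Ch_k\delta_k .
\end{equation}
The same comparison with the zero profile, together with \eqref{eq:hk}, gives
\begin{equation}\label{eq:size}
m_k,\ m'_k\leq Ch_k^2 .
\end{equation}

Next we bound the fluctuations. Since $|M_k|\leq1$, we obtain from \eqref{eq:derivs}, Lemma \ref{lem:cov} and \eqref{eq:hk} that
\[
\big(\E\|\nabla^j\Phi_k\|^2\big)^{1/2}\leq C\alpha_j\kappa^{|k-j|/2}\leq Ch_k\kappa^{|k-j|/4}.
\]
For every finitely supported sequence $(t_k)$, the Gaussian Poincar\'e inequality now gives
\[
\mathrm{Var}_\mu\Big(\sum_k\frac{t_k}{h_k}\Phi_k\Big)\leq C\sum_j\Big(\sum_k|t_k|\kappa^{|k-j|/4}\Big)^2\leq C\sum_kt_k^2 .
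\]
The same holds for $\Phi'_k$ under $\mu'$.

Let $(t_k)$ be any square summable sequence, and consider the three series
\[
\sum_k\frac{t_k}{h_k}(\Phi_k-m_k),\qquad\sum_k\frac{t_k}{h_k}(\Phi'_k-m'_k),\qquad\sum_k\frac{t_k}{h_k}(\Phi_k-\Phi'_k).
\]
The first converges in $L^2(\mu)$ and the second in $L^2(\mu')$. By \eqref{eq:size}, $\sum_kt_k^2(\Phi_k+\Phi'_k)/h_k^2$ is finite almost everywhere. So the third series converges almost everywhere, by Lemma \ref{lem:inv} and Cauchy--Schwarz. As $\mu\sim\mu'$, all three converge in measure. Consequently the numerical series $\sum_kt_k(m_k-m_k')/h_k$ converges.

Since $(t_k)\in\ell^2$ was arbitrary, $(m_k-m'_k)/h_k$ is square summable. By \eqref{eq:means}, so is $|\alpha_k^2-(\alpha'_k)^2|/h_k$. Finally,
\[
|\alpha_k-\alpha'_k|=\frac{|\alpha_k^2-(\alpha'_k)^2|+|\alpha_k-\alpha'_k|\,\delta_k}{h_k}\leq\frac{|\alpha_k^2-(\alpha'_k)^2|}{h_k}+\delta_k ,
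\]
so $\alpha-\alpha'\in\ell^2$. \qed

\section{Examples}\label{sec:examples}

\subsection{Half stationary shifts}

\begin{proof}[Proof of Corollary \ref{cor:family}]
For $n\geq1$ we have $\theta_n=2\sqrt p+a_nn^{-1/2}\,v/\sqrt p+O(1/n)$, and $v/\sqrt p$ is a unit vector. So the shift is nonsingular, it is proper exactly when $\sum a_n^2/n=\infty$, and its amplitude differs by an $L^2$ function from $|F|$, where
\[
F(t)=\sum_{n\geq1}\frac{a_n}{\sqrt n}\,e^{int}.
\]
Let $F_m(t)=\sum_{n=1}^mn^{-1/2}e^{int}$ and $f(t)=\sqrt\pi\,(-it)^{-1/2}$. It is classical that $F_\infty-f$ is bounded on $(0,\pi]$. We have $|F_m|\leq2\sqrt m$, and summation by parts gives $|F_\infty(t)-F_m(t)|\leq C/(t\sqrt m)$. Use the first bound for $t<1/m$ and the second for $t\geq1/m$. This shows that $F_m-f1_{[1/m,\pi]}$ is bounded in $L^2(0,\pi)$, uniformly in $m$.

Write $d_m=a_m-a_{m+1}$, a summable sequence. Then $F=(\lim a_n)F_\infty+\sum_md_mF_m$, and therefore
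\[
F(t)-a_{\lceil1/t\rceil}f(t)\in L^2(0,\pi).
\]
The oscillations of $(a_n)$ on the intervals $[2^k,2^{k+1}]$ are summable in $k$. So the shift is regular with profile $\alpha_k=a_{2^k}$. For the same reason, $\sum_k(a_{2^k}-a'_{2^k})^2$ and $\sum_n(a_n-a'_n)^2/n$ converge or diverge together. Now apply Theorem \ref{thm:class}. In the nonproper case ergodicity is clear.
\end{proof}

\begin{cor}\label{cor:turb}
Isomorphism of ergodic nonsingular Bernoulli shifts on two symbols is not classifiable by countable structures. In particular it has no complete Borel invariant with values in a Polish space.
\end{cor}

\begin{proof}
For $X\subset\N$ let $a_n^X=1+2^{-j}j^{-1/2}1_X(j)$ when $4^j\leq\log_2n<4^{j+1}$ and $j\geq1$. Put $\mu_n(1)=\frac12+a_n^X/(2\sqrt n)$ for $n\geq16$, and $\mu_n(1)=\frac12$ otherwise. The sequence $a^X$ has bounded variation and tends to $1$. By Corollary \ref{cor:family} the shift is ergodic, and the shifts of $X$ and $X'$ are isomorphic if and only if $\sum_{j\in X\triangle X'}1/j<\infty$. This equivalence relation on subsets of $\N$ is turbulent, so it is not classifiable by countable structures \cite{Hjo}.
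\end{proof}

\subsection{Further consequences of the isomorphism theorem}

\begin{cor}
Let $T$ be a proper tame nonsingular Bernoulli shift.
\begin{enumerate}
\item[(i)] $T$ is isomorphic to a nonsingular Gaussian system and to a nonsingular Poisson suspension.
\item[(ii)] $T$ is isomorphic to $T^{-1}$ and is the time one map of a nonsingular flow.
\item[(iii)] $T$ is isomorphic to a Bernoulli shift on two symbols whose marginals are uniform for all $n<0$.
\end{enumerate}
\end{cor}

\begin{proof}
(i) We have shown that $T\cong G_\rho$ and $T\cong\prod_aP_{(\mu_n(a))}\times B$. By Ornstein's theory, $B$ is isomorphic to the unit translation of the Poisson process on $\R$. So $T$ is isomorphic to the Poisson suspension of the unit translation of $(\Z\times S)\sqcup\R$, with intensity $\mu_n(a)$ on the first part and Lebesgue measure on the second.

(ii) The inverse of $T$ is isomorphic to the Bernoulli shift with marginals $\mu_{-n}$, which has the same function $D$. In Fourier coordinates, the affine isometry which defines $G_\rho$ is the time one map of the continuous flow
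\[
\hat h(t)\longmapsto e^{-i\tau t}\hat h(t)+\frac{e^{-i\tau t}-1}{e^{-it}-1}\,\hat b(t),\qquad\tau\in\R .
\]
This flow induces a nonsingular flow on the Gaussian space.

(iii) The even function $|e^{it}-1|(\rho(t)+1)$ is in $L^2$ and has an integrable logarithm. So it is the modulus of an outer function $\sum_{n\geq0}c_ne^{int}$ with real coefficients. Let $u_n=\sum_{0\leq k\leq n}c_k$. By \eqref{eq:Drho} this sequence is tame. It vanishes for $n<0$, so it lies in $\ell^4$ by Lemma \ref{lem:l4}. Take $\mu'_n(1)=(1+u_n)/2$ when $|u_n|\leq\frac12$, and $\mu'_n(1)=\frac12$ otherwise. This shift is tame, and its amplitude differs from $\rho$ by a function in $L^2$. Theorem \ref{thm:iso} applies.
\end{proof}

\subsection{Open problems}

Our classification is complete only for regular shifts whose profile stays away from the critical value. For the other tame shifts we have proved only the sufficient condition of Theorem \ref{thm:iso}.

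\begin{problem}
Does Theorem \ref{thm:class}(ii) extend to conservative shifts whose profile tends to $\sqrt2$? What is a complete invariant for all conservative nonsingular Bernoulli shifts?
\end{problem}

The inhomogeneous Markov shifts of \cite{Kos} are not covered by our argument, because Lemma \ref{lem:poisson} relies on independence.

\begin{problem}
Is every conservative Markov shift of that class, under a growth condition analogous to tameness, isomorphic to a nonsingular Bernoulli shift?
\end{problem}

\end{document}
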